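\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,hyperref}
\usepackage[margin=2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{slopetheorem*}{Slope Theorem}
\newtheorem*{comptheorem*}{Comparison Theorem}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\OOO{\mathscr{O}}
\newcommand\FFF{\mathscr{F}}
\newcommand\CCC{\mathscr{C}}
\newcommand\Prob{\mathbf{P}}
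\newcommand\Pic{\operatorname{Pic}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\rk{\operatorname{rk}}
\newcommand\vol{\operatorname{vol}}
\newcommand\mult{\operatorname{mult}}

\title{Degrees of Fano varieties of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The anticanonical degree of a smooth $n$-dimensional Fano variety of Picard rank one is conjectured to be at most $(n+1)^n$. We establish this bound for varieties of index one in every dimension, and for varieties of every index in dimension at most seven. The same bound holds for all klt Fano varieties with semistable tangent sheaf, and therefore for all birationally solid and $G$-solid Fano varieties. In each case only the projective space attains it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

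The degree $(-K_X)^n$ of a smooth Fano variety $X$ of dimension $n$ and Picard rank one is at most $(n(n+1))^n$, by the work of Nadel, Campana and Koll\'ar--Miyaoka--Mori \cite{Nad,Cam,KMM}. Ran and Clemens found a much smaller bound under a stability assumption.

\begin{theorem*}[\cite{RC}]
Let $X$ be a smooth Fano variety of dimension $n$ with $\rho(X)=1$. If $T_X$ is semistable, then $(-K_X)^n\leqslant(2n)^n$.
\end{theorem*}

The expected bound is $(n+1)^n$, the degree of $\PP^n$. It follows from the classification for $n\leqslant3$, and Hwang proved it for $n=4$ \cite{Hwa03}. We obtain it in the following cases.

\begin{maintheorem*}
Let $X$ be a smooth Fano variety of dimension $n$ with $\rho(X)=1$. Suppose that at least one of the following conditions holds:
\begin{enumerate}
\item $T_X$ is semistable;
\item $X$ has index one, that is, $\Pic(X)=\ZZ[-K_X]$;
\item $n\leqslant7$.
\end{enumerate}
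Then $(-K_X)^n\leqslant(n+1)^n$, with equality if and only if $X\simeq\PP^n$.
\end{maintheorem*}

The inequality does not hold for arbitrary Fano varieties.

\begin{example*}
The Fano variety $\PP(\OOO_{\PP^{n-1}}\oplus\OOO_{\PP^{n-1}}(n-1))$ has Picard rank two and degree $\frac{(2n-1)^n-1}{n-1}$. For $n=4$ this is $800>5^4$. Among singular varieties of Picard rank one, the cone $\PP(1,1,1,3)$ has degree $72>4^3$.
\end{example*}

Fujita proved that $(-K_X)^n\leqslant(n+1)^n$ for K-semistable Fano varieties \cite{Fuj18}, and Liu settled the case of equality for singular ones \cite{Liu}. Semistability of the tangent bundle does not imply K-semistability.

\begin{example*}
Let $X$ be a smooth linear section of $\mathrm{Gr}(2,5)\subset\PP^9$ of dimension $4$. Then $T_X$ is stable \cite{PW}, but $X$ is not K-semistable \cite{Fuj17}.
\end{example*}

The Main Theorem is a part of the following well-known conjecture, see \cite{Hwa03}.

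\begin{conjecture*}
Every smooth Fano variety $X$ of dimension $n$ with $\rho(X)=1$ satisfies $(-K_X)^n\leqslant(n+1)^n$.
\end{conjecture*}

We do not prove this conjecture in full. What remains is the case where $n\geqslant8$, the index is at least two, and $T_X$ is not semistable. Tangent bundles of Fano manifolds of Picard rank one were long expected to be semistable, but Kanemitsu found horospherical counterexamples \cite{Kan}, so this case is not empty.

Let us describe the proof. Its main ingredient bounds the degree of a divisor in terms of the restriction of the tangent bundle to a single curve.

\begin{slopetheorem*}
Let $X$ be a normal projective variety of dimension $n$, and let $C$ be a smooth projective curve in the smooth locus of $X$. Suppose that the slopes $\mu_1\geqslant\cdots\geqslant\mu_n$ of $T_X\vert_C$ are positive. Then every ample $\QQ$-Cartier Weil divisor $D$ on $X$ satisfies
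$$
D^n\leqslant\Big(\frac{n+1}{n}\Big)^n\,\frac{(D\cdot C)^n}{\mu_1\cdots\mu_n}.
$$
\end{slopetheorem*}

The idea of bounding orders of vanishing by slopes of bundles of jets is due to Ran and Clemens, who estimate the largest order of vanishing of a section. We estimate the average order instead, by taking the determinant of the jets of all sections at once, as in the classical Pl\"ucker formula for curves. That the average order leads to the sharp constant is the observation behind \cite{Fuj18}, where the average is controlled by K-stability.

If $T_X$ is semistable, we can choose $C$ so that all the slopes are equal. Then the argument bounds the whole Hilbert function, and it needs neither smoothness nor an assumption on the Picard rank.

\begin{comptheorem*}
Let $X$ be a Fano variety of dimension $n$ with klt singularities such that $T_X$ is semistable. Then
$$
(-K_X)^n\leqslant(n+1)^n\qquad\text{and}\qquad h^0(X,\OOO_X(-mK_X))\leqslant\binom{m(n+1)+n}{n}
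$$
for every $m\geqslant1$. If equality holds in the first inequality, or in the second one for some $m\geqslant1$, then $X\simeq\PP^n$.
\end{comptheorem*}

For smooth Fano varieties of Picard rank one, semistability of $T_X$ is known in index one \cite{Rei} and in dimension at most six \cite{PW,Hwa98}. We recall the short proofs below. In dimension seven, Hwang's argument leaves three possible types of Harder--Narasimhan filtration, and for each of them the Slope Theorem gives a bound slightly larger than $8^7$. We close the gap using the conditions that minimal rational curves impose on jets. Such curves were used to estimate degrees in \cite{Hwa03} and, for K-semistable varieties, in \cite{LM}.

The Comparison Theorem also applies in equivariant birational geometry. Let $G$ be a finite subgroup of $\Aut(X)$, possibly trivial. We call a Fano variety $X$ \emph{$G$-solid} if it is not $G$-birational to a $G$-Mori fiber space over a base of positive dimension. For instance, $G$-birationally rigid Fano varieties are $G$-solid.

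\begin{corollary*}[Solid Fano varieties]
Let $X$ be a $G$-solid Fano variety of dimension $n$. Then $(-K_X)^n\leqslant(n+1)^n$, with equality only if $X\simeq\PP^n$.
\end{corollary*}

Equality occurs for $\mathfrak{A}_6$ acting on $\PP^2$ and for $\mathfrak{A}_7$ acting on $\PP^3$, because these simple groups do not act faithfully on rational varieties of smaller dimension \cite{DI}.

Section~\ref{section:tangent} contains the known facts about tangent sheaves that we need, and reduces the corollary to the Comparison Theorem. The Slope Theorem is proved in Section~\ref{section:slope}. Section~\ref{section:semistable} contains the proof of the Comparison Theorem, and Section~\ref{section:unstable} deals with the remaining sevenfolds.

\medskip
\noindent
\textbf{Notations.}
We use the following conventions:
\begin{itemize}
\item varieties are irreducible and defined over $\CC$, and Fano varieties have klt singularities;
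\item $n$ is the dimension of $X$, and in the proofs for Fano varieties we assume that $n\geqslant2$, the case of $\PP^1$ being clear;
\item $\rho(X)$ is the rank of $\Pic(X)$, and $T_X$ is the dual of the sheaf $\Omega^1_X$;
\item on a Fano variety, semistability means slope semistability with respect to $-K_X$;
\item the \emph{slopes} of a torsion-free sheaf are the slopes of the quotients of its Harder--Narasimhan filtration, each repeated as many times as the rank of the quotient;
\item for $u\in\ZZ_{\geqslant0}^n$, we put $|u|=\sum u_i$ and $\langle\mu,u\rangle=\sum\mu_iu_i$, and for $t\in\RR$ we put $t_+=\max(t,0)$;
\item $\varepsilon(D,P)=\inf_\Gamma(D\cdot\Gamma)/\mult_P(\Gamma)$ is the Seshadri constant of an ample $\QQ$-Cartier divisor $D$ at a smooth point $P$, where $\Gamma$ runs through the curves containing $P$.
\end{itemize}

\section{Geometry of the tangent sheaf}
\label{section:tangent}

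In this section, $X$ is a Fano variety and
\begin{equation}
\label{equation:HN}
0=\FFF_0\subset\FFF_1\subset\cdots\subset\FFF_k=T_X
\end{equation}
is the Harder--Narasimhan filtration of its tangent sheaf.

\subsection{Slopes and foliations}

On a smooth projective curve, tensor products and symmetric and exterior powers of semistable bundles are semistable, and a semistable bundle of positive degree is ample \cite[Chapter~3]{HL}. We pass from $X$ to a curve by the restriction theorem.

\begin{theorem}[\cite{Fle}]
\label{theorem:restriction}
Let $C$ be the intersection of $n-1$ general members of $|-bK_X|$, where $b$ is sufficiently large and divisible. Then $C$ is a smooth curve in the smooth locus of $X$, the quotients of \eqref{equation:HN} are locally free along $C$, and \eqref{equation:HN} restricts to the Harder--Narasimhan filtration of $T_X\vert_C$.
\end{theorem}

\begin{lemma}
\label{lemma:foliation}
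Suppose that $0<j<k$ and all slopes of $\FFF_j$ are positive. Then $\FFF_j$ is a foliation.
\end{lemma}

\begin{proof}
The Lie bracket gives an $\OOO_X$-linear map $\bigwedge^2\FFF_j\to T_X/\FFF_j$. Restrict it to a curve $C$ as above, and let $\nu>0$ be the smallest slope of $\FFF_j\vert_C$. The slopes of the source are at least $2\nu$, and those of the target are less than $\nu$. So the map vanishes on $C$. These curves cover a dense subset of $X$ and the target is torsion-free, so the map is zero.
\end{proof}

\begin{theorem}[{\cite{BM}, \cite[Theorem~1]{KST}}]
\label{theorem:leaves}
Let $\FFF$ be a foliation on a normal projective variety that is regular along a complete curve $C$ in the smooth locus. If $\FFF\vert_C$ is ample, then the leaf through any point of $C$ is algebraic, and the closure of the leaf through a general point of $C$ is rationally connected.
\end{theorem}

The next statement shows that the corollary in the Introduction follows from the Comparison Theorem.

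\begin{corollary}
\label{corollary:solid}
If $X$ is $G$-solid, then $T_X$ is semistable.
\end{corollary}

\begin{proof}
Suppose that $k\geqslant2$. The sheaf $\FFF_1$ is semistable of positive slope, and it is $G$-invariant by uniqueness of \eqref{equation:HN}. By Lemma~\ref{lemma:foliation} and Theorems~\ref{theorem:restriction} and~\ref{theorem:leaves}, it is a foliation whose general leaves are algebraic with rationally connected closures. These closures are the general fibers of a $G$-equivariant dominant rational map $X\dashrightarrow Z$ with $0<\dim Z<n$. Resolve this map equivariantly and run the $G$-Minimal Model Program over $Z$, see \cite{BCHM,Pro}. Since the general fiber is uniruled, we obtain a $G$-Mori fiber space whose base dominates $Z$. Hence $X$ is not $G$-solid.
\end{proof}

\subsection{Smooth varieties of Picard rank one}
\label{subsection:rank-one}

Now let $X$ be smooth with $\Pic(X)=\ZZ[H]$, where $H$ is ample.

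\begin{lemma}[cf. \cite{Rei}]
\label{lemma:quotients}
If $\mathscr{Q}$ is a non-zero torsion-free quotient of $T_X$, then $c_1(\mathscr{Q})=jH$ with $j\geqslant1$. In particular, all slopes of $T_X$ are positive, and $T_X$ is stable if $-K_X\sim H$.
\end{lemma}

\begin{proof}
We may assume that $c=\rk\mathscr{Q}<n$. The inclusion $\mathscr{Q}^\vee\subset\Omega^1_X$ gives a non-zero section of $\Omega^c_X(jH)$. For $j<0$ this contradicts Akizuki--Nakano vanishing, and for $j=0$ it contradicts $h^0(X,\Omega_X^c)=h^c(X,\OOO_X)=0$. If $-K_X\sim H$, it follows that every proper saturated subsheaf of $T_X$ has non-positive degree.
\end{proof}

Fix an irreducible dominating family of rational curves on $X$ of the smallest anticanonical degree, and denote this degree by $\ell$. We use the following standard facts, see \cite[II.3.7, IV.2.9]{Kol} and \cite[Section~1]{Hwa01}.
\begin{itemize}
\item A general member of the family avoids any given closed subset of codimension two.
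\item A general member is \emph{standard}. This means that its normalization $f\colon\PP^1\to X$ is an immersion with normal bundle
$$
N_f\simeq\OOO_{\PP^1}(1)^{\oplus(\ell-2)}\oplus\OOO_{\PP^1}^{\oplus(n+1-\ell)}.
$$
\item For a general point $P\in X$, the closure $\CCC_P$ of the set of tangent directions of standard members through $P$ has pure dimension $\ell-2$. We regard $\CCC_P$ as a subset of the projective space of lines in $T_{X,P}$.
\end{itemize}

\begin{theorem}[{\cite[Proposition~2.7]{ADK}, for $\rho(X)=1$}]
\label{theorem:ADK}
If $T_X$ has a non-zero subsheaf whose pullback to the normalization of a general member of the family is an ample vector bundle, then $X\simeq\PP^n$.
\end{theorem}

\begin{lemma}[cf. \cite{Hwa98}]
\label{lemma:Hwang}
Let $\FFF=\FFF_j$ with $0<j<k$, and let $f\colon\PP^1\to X$ be a general member of the family. Put $d=\rk\FFF$ and $a=\deg f^*\FFF$. Then $f(\PP^1)$ is not tangent to $\FFF$ at its general point, and
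$$
\ell\geqslant a+2,\qquad d\geqslant a+1,\qquad na>\ell d.
$$
\end{lemma}

\begin{proof}
The last inequality says that the slope of $\FFF$ exceeds that of $T_X$. By Lemmas~\ref{lemma:foliation} and~\ref{lemma:quotients}, the sheaf $\FFF$ is a foliation, and it is regular along $f(\PP^1)$. If the curve were tangent to $\FFF$, then $f^*(T_X/\FFF)$ would carry the Bott connection. It would then have degree zero, contrary to Lemma~\ref{lemma:quotients}.

Thus the map of sheaves $f^*\FFF\to N_f$ is injective. So $a\leqslant\ell-2$, and every line bundle summand of $f^*\FFF$ has degree at most $1$. If $a\geqslant d$, then $f^*\FFF\simeq\OOO_{\PP^1}(1)^{\oplus d}$, and $X\simeq\PP^n$ by Theorem~\ref{theorem:ADK}. This is impossible because $T_{\PP^n}$ is stable.
\end{proof}

\begin{corollary}
\label{corollary:types}
If $n\leqslant6$, then $T_X$ is semistable. If $n=7$ and $T_X$ is not semistable, then $k=2$, $\ell\in\{3,4,5\}$, and the sheaf $\FFF_1$ has $d=\ell-1$ and $a=\ell-2$.
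\end{corollary}

\begin{proof}
Lemma~\ref{lemma:Hwang} gives $na>\ell d\geqslant(a+1)(a+2)$ with $a$ a positive integer. There are no solutions for $n\leqslant6$. For $n=7$ we get $a\in\{1,2,3\}$, and $\ell d<7a$ forces $\ell=a+2$ and $d=a+1$. So $\ell$ determines $d$, and \eqref{equation:HN} has only one proper non-zero term.
\end{proof}

\section{Proof of the Slope Theorem}
\label{section:slope}

Let $X$ be a normal projective variety, and let $C$ be a smooth projective curve in its smooth locus. Let
$$
0=F_0\subset F_1\subset\cdots\subset F_k=T_X\vert_C
$$
be the Harder--Narasimhan filtration, and let $\mu_1\geqslant\cdots\geqslant\mu_n$ be the slopes. Put $d_j=\rk F_j$, and denote by $\nu_j$ the slope of $F_j/F_{j-1}$. Thus $\mu_i=\nu_j$ for $d_{j-1}<i\leqslant d_j$.

\subsection{Exponents of sections}
\label{subsection:exponents}

We call local coordinates $x_1,\ldots,x_n$ at a point $P\in C$ \emph{adapted} if, for every $j$, the fiber of $F_j$ at $P$ is given by the equations $dx_i=0$ with $i>d_j$. The \emph{multidegree} of a monomial $x^u$ is the vector $\alpha\in\ZZ_{\geqslant0}^k$ with
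$$
\alpha_j=\sum_{d_{j-1}<i\leqslant d_j}u_i.
$$
Note that $\langle\mu,u\rangle=\sum\nu_j\alpha_j$. We order monomials of the same degree by comparing first their multidegrees and then their exponents, both lexicographically.

Let $D$ be a Weil divisor on $X$, and let $s$ be a non-zero element of $V=H^0(X,\OOO_X(D))$. Trivialize $\OOO_X(D)$ near $P$. The \emph{leading form} of $s$ is the non-zero homogeneous part of lowest degree of its Taylor series. If $x^u$ is the largest monomial of the leading form, we call $u$ the \emph{exponent} of $s$. Let $U_P(D)\subset\ZZ_{\geqslant0}^n$ be the set of exponents of all non-zero sections. By Gaussian elimination, it has exactly $\dim V$ elements.

\begin{proposition}
\label{proposition:average}
For all but finitely many points $P\in C$, and for any adapted coordinates at $P$, one has
$$
\sum_{u\in U_P(D)}\langle\mu,u\rangle\leqslant(D\cdot C)\dim V.
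$$
\end{proposition}

\begin{proof}
Put $L=\OOO_X(D)\vert_C$. Let $J$ be the restriction to $C$ of the bundle of $t$-jets of $\OOO_X(D)$ on the smooth locus of $X$. Its fiber at $P$ is $\OOO_X(D)\otimes\OOO_X/\mathfrak{m}_P^{t+1}$, so the jets are taken in all $n$ directions. Since $X$ is irreducible and $V$ is finite-dimensional, we can choose $t$ such that $V$ embeds into one fiber of $J$. Then the evaluation map $V\otimes\OOO_C\to J$ is injective on all but finitely many fibers.

Say that a multidegree $\beta$ \emph{precedes} $\alpha$ if $|\beta|<|\alpha|$, or if $|\beta|=|\alpha|$ and $\beta$ is lexicographically larger than $\alpha$. For $|\alpha|\leqslant t$, let $J^\alpha\subset J$ consist of the jets that contain no monomial whose multidegree precedes $\alpha$.

This condition does not depend on the trivialization or on the adapted coordinates. Indeed, it says that the jet vanishes to order at least $|\alpha|$, and that its part of degree $|\alpha|$ involves only multidegrees that are lexicographically at most $\alpha$. The linear part of a change of adapted coordinates replaces a variable by a combination of variables from the same block and later blocks, and this cannot increase a multidegree lexicographically.

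So the $J^\alpha$ form a decreasing filtration of $J$ by subbundles. The quotient of $J^\alpha$ by the next term is
$$
E_\alpha=L\otimes\bigotimes_{j=1}^k\Sym^{\alpha_j}\big((F_j/F_{j-1})^\vee\big).
$$
This bundle is semistable of slope $D\cdot C-\sum\nu_j\alpha_j$.

Take the induced filtration of $V\otimes\OOO_C$. Its quotients are subsheaves $V_\alpha\subset E_\alpha$. Put $h_\alpha=\rk V_\alpha$, so that $\sum h_\alpha=\dim V$. By semistability,
$$
0=\deg(V\otimes\OOO_C)=\sum_\alpha\deg V_\alpha\leqslant\sum_\alpha h_\alpha\Big(D\cdot C-\sum_j\nu_j\alpha_j\Big).
$$
Outside a finite subset of $C$, the maps from $V\otimes\OOO_C$ to $J$ and to all the bundles $J/J^\alpha$ have constant rank. At such a point $P$, exactly $h_\alpha$ elements of $U_P(D)$ have multidegree $\alpha$. The displayed inequality is then the required one.
\end{proof}

\subsection{Counting exponents}

Suppose that $\mu_n>0$ and $D$ is ample and $\QQ$-Cartier. Put
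$$
\lambda=\frac{n+1}{n}\,D\cdot C.
$$
Let $\Prob$ be the measure on $\RR_{\geqslant0}^n$ with density $(n+1)!\,(1-\xi_1-\cdots-\xi_n)_+$. Its total mass is $1$. For $m\geqslant1$ and $u\in\ZZ^n_{\geqslant0}$, put
$$
\xi_m(u)=\frac{1}{m\lambda}(\mu_1u_1,\ldots,\mu_nu_n).
$$

\begin{lemma}
\label{lemma:count}
Let $\Pi\subset\RR^n_{\geqslant0}$ be a convex polyhedron. Suppose that, for infinitely many $m$ such that $mD$ is Cartier, there are a point $P\in C$ and adapted coordinates such that the inequality of Proposition~\ref{proposition:average} holds for $mD$, and $\xi_m(u)\in\Pi$ for all $u\in U_P(mD)$. Then
$$
D^n\leqslant\frac{\lambda^n}{\mu_1\cdots\mu_n}\,\Prob(\Pi).
$$
\end{lemma}

\begin{proof}
The average of $\langle\mu,u\rangle/(m\lambda)$ over $U_P(mD)$ is at most $n/(n+1)$. Therefore
$$
\frac{h^0(X,\OOO_X(mD))}{n+1}\leqslant\sum_{u\in U_P(mD)}\Big(1-\frac{\langle\mu,u\rangle}{m\lambda}\Big)\leqslant\sum_{\substack{u\in\ZZ_{\geqslant0}^n\\ \xi_m(u)\in\Pi}}\Big(1-\frac{\langle\mu,u\rangle}{m\lambda}\Big)_+.
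$$
The left-hand side is $m^nD^n/(n+1)!+o(m^n)$. The right-hand side is a Riemann sum over a lattice of covolume $\mu_1\cdots\mu_n/(m\lambda)^n$, so it equals
$$
\frac{(m\lambda)^n}{\mu_1\cdots\mu_n}\cdot\frac{\Prob(\Pi)}{(n+1)!}+o(m^n).
$$
It remains to let $m$ tend to infinity.
\end{proof}

The Slope Theorem is the case $\Pi=\RR^n_{\geqslant0}$ of this lemma.

\begin{remark}
Let $X$ be any smooth Fano variety with $\Pic(X)=\ZZ[H]$, and take $C$ as in Theorem~\ref{theorem:restriction}. By Lemma~\ref{lemma:quotients}, every quotient of \eqref{equation:HN} has positive degree, so $\mu_i\geqslant(H\cdot C)/n$ for all $i$. Hence $H^n\leqslant(n+1)^n$, whatever the index of $X$ is.
\end{remark}

\section{Proof of the Main Theorem: semistable case}
\label{section:semistable}

Here we prove the Comparison Theorem. By Lemma~\ref{lemma:quotients} and Corollary~\ref{corollary:types}, it implies the Main Theorem in cases (1) and (2), and also for $n\leqslant6$.

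Let $X$ be a Fano variety with semistable tangent sheaf, and take $C$ as in Theorem~\ref{theorem:restriction}. Then $\mu_i=(-K_X\cdot C)/n$ for all $i$, so the Slope Theorem gives
$$
(-K_X)^n\leqslant(n+1)^n.
$$
Fix a very general point $P\in C$, and put $U_m=U_P(-mK_X)$ and $N_m=h^0(X,\OOO_X(-mK_X))$. By Proposition~\ref{proposition:average}, for every $m\geqslant1$ we have
\begin{equation}
\label{equation:average}
\sum_{u\in U_m}|u|\leqslant mnN_m.
\end{equation}
As in \cite{Fuj18,Liu}, we treat the cases of equality by means of Seshadri constants.

\begin{theorem}[\cite{LZ}]
\label{theorem:LZ}
Let $Y$ be a klt Fano variety of dimension $n$. If $\varepsilon(-K_Y,P)>n$ for a smooth point $P\in Y$, then $Y\simeq\PP^n$.
\end{theorem}

\begin{lemma}
Put $r=m(n+1)$. Then $N_m\leqslant\binom{r+n}{n}$, and equality implies that $X\simeq\PP^n$.
\end{lemma}

\begin{proof}
By \eqref{equation:average}, we have
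$$
mN_m\leqslant\sum_{u\in U_m}(r-|u|)\leqslant\sum_{u\in\ZZ_{\geqslant0}^n}(r-|u|)_+=\sum_{j=0}^{r-1}\binom{j+n}{n}=\binom{r+n}{n+1}=m\binom{r+n}{n}.
$$
Suppose that equality holds. Then $|u|\leqslant r$ for all $u\in U_m$. Comparing cardinalities, we get $U_m=\{u:|u|\leqslant r\}$. Thus every $r$-jet at $P$ is the jet of a section of $\OOO_X(-mK_X)$.

Let $\Gamma$ be an irreducible curve through $P$. Choose a section whose leading form has degree $r$ and does not vanish at any tangent direction of $\Gamma$ at $P$. Its divisor does not contain $\Gamma$, so $-mK_X\cdot\Gamma\geqslant r\mult_P(\Gamma)$. Hence $\varepsilon(-K_X,P)\geqslant n+1$, and Theorem~\ref{theorem:LZ} applies.
\end{proof}

Let $\sigma\colon\widetilde{X}\to X$ be the blow-up of $P$, and let $E$ be its exceptional divisor. For $t\geqslant0$, put $v(t)=\vol(\sigma^*(-K_X)-tE)$.

\begin{theorem}[{\cite[Theorem~2.3]{Fuj18}}]
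\label{theorem:Fujita}
One has $v(t)\geqslant(-K_X)^n-t^n$ for all $t\geqslant0$. If equality holds for all $t\in[0,t_0]$, then $\varepsilon(-K_X,P)\geqslant t_0$.
\end{theorem}

\begin{lemma}
If $(-K_X)^n=(n+1)^n$, then $X\simeq\PP^n$.
\end{lemma}

\begin{proof}
The number of elements $u\in U_m$ with $|u|\geqslant j$ is $h^0(X,\OOO_X(-mK_X)\otimes\mathfrak{m}_P^j)$. So \eqref{equation:average} can be rewritten as
$$
\int_0^\infty h^0\big(X,\OOO_X(-mK_X)\otimes\mathfrak{m}_P^{\lceil mt\rceil}\big)\,dt\leqslant nN_m.
$$
Multiply by $n!/m^n$ and let $m$ tend to infinity through multiples of the Cartier index of $K_X$. By Fatou's lemma and Theorem~\ref{theorem:Fujita},
$$
n(n+1)^n\geqslant\int_0^\infty v(t)\,dt\geqslant\int_0^{n+1}\big((n+1)^n-t^n\big)\,dt=n(n+1)^n.
$$
Since $v$ is continuous, we get $v(t)=(n+1)^n-t^n$ on $[0,n+1]$. Then $\varepsilon(-K_X,P)\geqslant n+1$, and $X\simeq\PP^n$ by Theorem~\ref{theorem:LZ}.
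\end{proof}

The Comparison Theorem is proved. Together with Corollary~\ref{corollary:solid}, it gives the bound for $G$-solid Fano varieties.

\section{Proof of the Main Theorem: unstable case}
\label{section:unstable}

Only the following statement is left.

\begin{theorem}
\label{theorem:seven}
Let $X$ be a smooth Fano sevenfold with $\rho(X)=1$ such that $T_X$ is not semistable. Then $(-K_X)^7<8^7$.
\end{theorem}

We keep the notation of Subsection~\ref{subsection:rank-one} and take $C$ as in Theorem~\ref{theorem:restriction}. By Corollary~\ref{corollary:types}, we have $\ell\in\{3,4,5\}$, and the only proper non-zero term $\FFF$ of \eqref{equation:HN} has rank $d=\ell-1$.

Neither the map $\xi_m$ nor the bound in Lemma~\ref{lemma:count} changes when all degrees on $C$ are multiplied by the same positive number. Since $\rho(X)=1$, we may therefore compute degrees on a minimal rational curve instead of $C$. For $D=-K_X$, this gives
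\begin{equation}
\label{equation:slopes}
\lambda=\frac{8\ell}{7},\qquad\mu_1=\cdots=\mu_d=\frac{\ell-2}{\ell-1},\qquad\mu_{d+1}=\cdots=\mu_7=\frac{2}{8-\ell}.
\end{equation}

\subsection{Conditions imposed by minimal rational curves}

Let $P$ be a general point of $C$. Since $C$ is general, $P$ is a general point of $X$.

\begin{lemma}[cf. \cite{Hwa03}]
\label{lemma:multiplicity}
Let $s$ be a non-zero section of $\OOO_X(-mK_X)$, let $\varphi$ be its leading form at $P$, and put $t=\deg\varphi$. Then $\varphi$ has multiplicity at least $t-m\ell$ at every point of $\CCC_P$.
\end{lemma}

\begin{proof}
By upper semicontinuity, it suffices to consider the tangent direction of a standard curve $f\colon\PP^1\to X$ with $f(0)=P$. Let $e\geqslant0$ be the multiplicity of $s$ at a general point of this curve. The part of $s$ of order $e$ in the normal directions is a non-zero section of
$$
f^*\OOO_X(-mK_X)\otimes\Sym^e(N_f^\vee).
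$$
This bundle is a sum of line bundles of degree at most $m\ell$. So the section vanishes at $0$ to order at most $m\ell$.

Choose analytic coordinates $y_1,\ldots,y_7$ at $P$ in which the branch of $f$ at $0$ is the $y_1$-axis. Then $s$ lies in the ideal $(y_2,\ldots,y_7)^e$. The components of our section are the coefficients in $s$ of the monomials of degree $e$ in $y_2,\ldots,y_7$. These are functions of $y_1$ vanishing to order at least $t-e$. Hence $t-e\leqslant m\ell$. Finally, $\varphi$ also lies in $(y_2,\ldots,y_7)^e$, so its multiplicity at the tangent direction of the branch is at least $e$.
\end{proof}

\begin{lemma}
\label{lemma:cut}
There are adapted coordinates at $P$ and a subset $I\subset\{1,\ldots,7\}$ of cardinality $d$ such that $7\in I$ and
$$
\sum_{i\in I}u_i\leqslant m\ell
$$
for all $m\geqslant1$ and all $u\in U_P(-mK_X)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:Hwang}, some irreducible component $Z$ of $\CCC_P\subset\PP^6$ contains a direction $O$ that is not tangent to $\FFF$. So we can choose adapted coordinates with $O=[0:\cdots:0:1]$. Recall that $\dim Z=\ell-2=d-1$.

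Let $Z_0$ be the zero set of the initial ideal of $Z$ for the monomial order of Subsection~\ref{subsection:exponents}. It is a union of coordinate subspaces. It is also the support of the flat limit of $Z$ under a one-parameter group of diagonal matrices \cite[Section~15.8]{Eis}. Therefore $Z_0$ has pure dimension $d-1$. It contains $O$, because $O$ is fixed by diagonal matrices. Choose a component of $Z_0$ through $O$. It has the form
$$
\Lambda=\{x_i=0\ \text{for all}\ i\notin I\}
$$
with $|I|=d$ and $7\in I$.

Let $s$ be a section of $\OOO_X(-mK_X)$ with leading form $\varphi$ and exponent $u$. On any finite set of monomials, our order is induced by an integral weight vector. So we can choose the one-parameter group in such a way that it also degenerates $\varphi$, up to scaling, to $x^u$. By Lemma~\ref{lemma:multiplicity} and upper semicontinuity, $x^u$ has multiplicity at least $|u|-m\ell$ along $\Lambda$. This multiplicity is $\sum_{i\notin I}u_i$, which gives the assertion.
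\end{proof}

\subsection{End of the proof}

Take $P\in C$ very general, so that Proposition~\ref{proposition:average} applies at $P$ to all the divisors $-mK_X$. By Lemma~\ref{lemma:cut} and \eqref{equation:slopes}, the assumption of Lemma~\ref{lemma:count} holds for
$$
\Pi=\Big\{\xi\in\RR^7_{\geqslant0}\ \Big\vert\ \sum_{i\in I}\frac{\xi_i}{\mu_i}\leqslant\frac78\Big\}.
$$
Put $\theta=1-\Prob(\Pi)$. Then
\begin{equation}
\label{equation:final}
(-K_X)^7\leqslant8^7R\,(1-\theta),\qquad\text{where}\quad R=\prod_{i=1}^7\frac{\ell}{7\mu_i}.
\end{equation}
The values of $R$ are as follows.
$$
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c|c}
\ell&d&\mu_1&\mu_7&R\\ \hline
3&2&1/2&2/5&(6/7)^2(15/14)^5<1.04\\
4&3&2/3&1/2&(6/7)^3(8/7)^4<1.08\\
5&4&3/4&2/3&(20/21)^4(15/14)^3<1.04
\end{array}
$$

To estimate $\theta$, put $S=\sum_{i\in I}\xi_i$. Integrating out the other coordinates, we find that the vector $(\xi_i)_{i\in I}$ has density $\frac{8!}{(8-d)!}(1-S)_+^{8-d}$ with respect to Lebesgue measure. Consequently, the vector $(\xi_i/S)_{i\in I}$ is independent of $S$ and uniformly distributed on the standard simplex. Moreover, for $0\leqslant x\leqslant1$ we have
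$$
\Prob(S>x)=\sum_{j=0}^{d-1}\binom{8}{j}x^j(1-x)^{8-j}.
$$
Since $\mu_i\leqslant\mu_1$ for all $i$, every point with $S>7\mu_1/8$ lies outside $\Pi$.

If $\ell=3$, then
$$
\theta\geqslant\Prob\Big(S>\frac{7}{16}\Big)\geqslant8\cdot\frac{7}{16}\Big(\frac{9}{16}\Big)^7>0.06.
$$
If $\ell=5$, then
$$
\theta\geqslant\Prob\Big(S>\frac{21}{32}\Big)\geqslant56\Big(\frac{21}{32}\Big)^3\Big(\frac{11}{32}\Big)^5>0.06.
$$
In both cases $R(1-\theta)<1.04\cdot0.94<1$.

Finally, let $\ell=4$. Here we use that $7\in I$. Put $\tau=\xi_7/S$. Then $\Prob(\tau\geqslant1/2)=1/4$, and
$$
\sum_{i\in I}\frac{\xi_i}{\mu_i}\geqslant2\xi_7+\frac32(S-\xi_7)=\frac{(3+\tau)S}{2}.
$$
So a point lies outside $\Pi$ if $\tau\geqslant1/2$ and $S>1/2$, and also if $\tau<1/2$ and $S>7/12$. We have
$$
\Prob\Big(S>\frac12\Big)=\frac{37}{256}>0.14,\qquad\Prob\Big(S>\frac7{12}\Big)=\frac{26203125}{429981696}>0.06.
$$
By independence, $\theta>\frac14\cdot0.14+\frac34\cdot0.06=0.08$. Hence $R(1-\theta)<1.08\cdot0.92<1$.

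In all three cases, \eqref{equation:final} gives $(-K_X)^7<8^7$. This proves Theorem~\ref{theorem:seven}, and with it the Main Theorem.

\end{document}
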